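\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\wtX}{\widetilde{X}_n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Op}{O_\prec}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{hyp}[Th]{Hypothesis}
\newtheorem{assum}[Th]{Assumption}
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\newtheorem{rmq}[Th]{Remark}

\title[Fluctuations of random semidefinite programs]{Optimal deformations of random matrices and the fluctuations of random semidefinite programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

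\begin{document}

\begin{abstract}
Take a symmetric $n\times n$ matrix with Haar distributed eigenvectors and a regular edge, and add to it the element of a given $k$-dimensional space of traceless matrices which minimises its largest eigenvalue. By duality, this is a semidefinite program with $k$ constraints and a random objective. Under an essentially sharp incoherence condition, we prove that its value is a Moreau envelope of the largest eigenvalue, up to a lower order error, and depends on the constraints only through their number.

We then determine the fluctuations for a GOE objective. They follow the Tracy--Widom law if $k\ll n^{1/3}$ and a new one-parameter family of laws if $k\asymp n^{1/3}$. For evenly spread constraints they are Gaussian if $n^{1/3+c}\le k=O(n)$. In particular, the Max-Cut relaxation satisfies a central limit theorem on the scale $n^{1/5}$.
\end{abstract}

\maketitle

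\noindent{\sl Math. Subj. Class.:} 60B20, 60F05, 90C22.

\tableofcontents

\section{Introduction}

The response of the largest eigenvalue of a random matrix to a deformation of finite rank is by now well understood. Baik, Ben Arous and P\'ech\'e \cite{BBP} discovered that its fluctuations change from Tracy--Widom to Gaussian when the strength of the deformation crosses a threshold, and the critical laws of the real case were found in \cite{BV}. Benaych-Georges, Guionnet and Ma\"ida \cite{BGM} showed that this dichotomy requires little of the matrix being deformed. For a deterministic matrix and a subcritical deformation in random directions, the extreme eigenvalues stick to the original ones, closely enough to inherit their fluctuations.

In these works the deformation is independent of the matrix. In optimisation it is chosen afterwards, in order to make the largest eigenvalue as small as possible. Given a space $L$ of traceless real symmetric $n\times n$ matrices, one computes
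\begin{equation}\label{val}
\val(A):=\min_{D\in L}\la_{\max}(A+D)=\max_{\rho\in\mathcal S}\Tr(A\rho),
\end{equation}
where $\mathcal S:=\{\rho\succeq0:\ \Tr\rho=1,\ \rho\perp L\}$. The right hand side is a semidefinite program with $k:=\dim L$ constraints besides the trace. This is the general form of a bounded, strictly feasible program: apply the congruence which sends the feasible matrix of maximal determinant to $I/n$. The largest eigenvalue is the case $k=0$, and we ask what becomes of the Tracy--Widom law when constraints are added.

The most studied case is the Max-Cut relaxation, where $L$ consists of the traceless diagonal matrices. For a GOE matrix, Montanari and Sen \cite{MS} proved that the value tends to $2$, and that a spike produces a transition of BBP type. Hastings \cite{H} and Aspelmeier and Moore \cite{AM} predicted that the optimiser has rank of order $n^{2/5}$. Esfandiari and Hajiaghayi \cite{EH} recently proved this, and computed the first correction to the value, of order $n^{-2/5}$. The fluctuations are much smaller than this correction. Their order was predicted, at positive temperature, by Aspelmeier and Braun \cite{AB}. Programs with Gaussian constraints have been studied through conic integral geometry \cite{AmB}. To our knowledge, the correction was not known for general constraints, and no limit law was known for \eqref{val} with a growing number of constraints.\\

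In this paper we treat arbitrary deterministic spaces $L$, subject to one incoherence condition. We show that the sticking phenomenon of \cite{BGM} survives the optimisation, but the value no longer sticks to the largest eigenvalue. It sticks to an explicit convex function of about $1+k^{3/5}n^{-1/5}$ eigenvalues, which is the same for all spaces of dimension $k$. The limit laws can then be read off the undeformed spectrum.

We now describe the model. Let $X_n=\diag(\la_1,\dots,\la_n)$ be deterministic, with $\la_1\ge\dots\ge\la_n$, let $O$ be a Haar orthogonal matrix with columns $v_1,\dots,v_n$, and set $\wtX:=OX_nO^T$. As in \cite{BGM}, a hypothesis concerns the spectrum and an assumption concerns the deformations.

\begin{hyp}\label{hyp}
There is a compactly supported probability measure $\mu$, with right edge $b$, such that $\mu([b-x,b])\asymp x^{3/2}$ for $0<x\le1$, and whose quantiles $\ga_j:=\max\{x:\mu([x,b])\ge j/n\}$ satisfy, uniformly in $j$,
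$$|\la_j-\ga_j|\le n^{-2/3+o(1)}\min(j,n+1-j)^{-1/3}.$$
\end{hyp}

Let $g:=\int(b-x)^{-1}d\mu(x)$, so that $1/g$ is the BBP threshold of \cite{BGM}. For $k\ge1$ we set
$$K:=\max\{1,k^{3/5}n^{-1/5}\},\qquad \eps:=(K/n)^{2/3},\qquad \tau:=\frac{k}{gn}.$$
The top $K$ eigenvalues fill a window of width about $\eps$, with spacing about $\eps/K$. If $A_1,\dots,A_k$ is an orthonormal basis of $L$ for the trace inner product, the operator norm
$$\si^2:=\|A_1^2+\dots+A_k^2\|$$
does not depend on the basis. Taking the trace shows that $\si^2\ge k/n$.

\begin{assum}\label{ass}
There is $\delta\in(0,2/3]$ such that $\si^2\le n^{-\delta}K$ for large $n$.
\end{assum}

Constraints which are evenly spread over $\R^n$ have $\si^2\asymp k/n$, and they satisfy this assumption for all $k\le n^{2-c}$. Examples are given in Section \ref{secex}. We show in Section \ref{secfail} that the results can fail as soon as $\si^2\gg K$.

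The function which replaces the largest eigenvalue is its Moreau envelope. For $\xi\in\R^n$, let
\begin{equation}\label{M}
M(\xi):=\max_{p_j\ge0,\ \sum p_j=1}\Big\{\sum_jp_j\xi_j-\frac\tau2\sum_jp_j^2\Big\}=\min_{y\in\R}\Phi_y(\xi),
\end{equation}
where $\Phi_y(\xi):=y+\frac1{2\tau}\sum_j(\xi_j-y)_+^2$. The optimal \emph{weights} $p$ and the optimal \emph{level} $y$ are related by $p_j=(\xi_j-y)_+/\tau$, and $M(\xi)=y+\frac\tau2\sum p_j^2$. Events are said to hold with \emph{overwhelming probability} if they fail with probability $O(n^{-C})$ for every $C$.

\begin{Th}\label{first}
Under Hypothesis \ref{hyp} and Assumption \ref{ass}, there is $c>0$ such that, with overwhelming probability,
$$|\val(\wtX)-M(\la)|\le n^{-c}\eps.$$
If $k\ge n^{1/3}$ and $p$ denotes the weights of $\la$, then moreover every maximiser $\rho$ satisfies $\max_J|\sum_{j\le J}(v_j^T\rho v_j-p_j)|\le n^{-c}$.
\end{Th}

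When $K$ is large this precision is not enough for the fluctuations, which live on the scale $\eps/K$. Theorem \ref{stick} below reaches that scale when $\si$ is bounded. For the GOE, the two results give the following picture.

\begin{Th}\label{main}
Let $W$ be a GOE matrix, with $\E W_{ij}^2=(1+\delta_{ij})/n$, and let $L$ be deterministic and satisfy Assumption \ref{ass}. Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the $\mathrm{Airy}_1$ point process, that is, the limit of the sequence $n^{2/3}(\la_j(W)-2)$.
\begin{enumerate}
\item If $kn^{-1/3}\to\kappa\in[0,\infty)$, then $n^{2/3}(\val(W)-2)$ converges in law to
$$\mathcal M_\kappa:=\max_{p_j\ge0,\ \sum p_j=1}\Big\{\sum_jp_j\mathfrak a_j-\frac\kappa2\sum_jp_j^2\Big\}.$$
For $\kappa=0$ this is the Tracy--Widom law.
\item If $k\ge n^{1/3+c}$ for some $c>0$, then, in probability,
$$\val(W)=2-\Big(\frac57+o(1)\Big)\ell,\qquad \ell:=\Big(\frac{15\pi k}{4n^2}\Big)^{2/5}.$$
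\item If $k\ge n^{1/3+c}$ and $\si$ is bounded, there are deterministic numbers $e_n$ such that
$\frac25\,n\sqrt\ell\,(\val(W)-e_n)$ converges in law to a standard Gaussian variable.
\end{enumerate}
\end{Th}

Part (3) applies to the Max-Cut relaxation (Corollary \ref{maxcut}). Part (1) extends to critically spiked matrices (Remark \ref{spiked}). We do not determine the fluctuations when $k\gg n$, nor when $kn^{-1/3}$ tends to infinity more slowly than every power of $n$. We also use orthogonal invariance throughout, so a Wigner objective is covered only when $L$ is in generic position.\\

The form of \eqref{M} comes from second order perturbation theory. For $\rho=\sum p_jv_jv_j^T$, a small deformation $D$ changes the attainable energy by $\Tr(D\rho)+g\Tr(D^2)/n$. The projection of $\rho$ on $L$ has squared norm close to $2k\sum p_j^2/n^2$, whatever $L$ is, and minimising over $D\in L$ gives $-\frac\tau2\sum p_j^2$.

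Section \ref{secfirst} proves this by matching upper and lower bounds. For diagonal $L$, the problem \eqref{M}, the dual certificate built from a Gaussian frame, and the resolvent correction of the test vectors already appear in \cite{EH}, which is the closest earlier work. That paper uses the independence of the rows of the frame, and restores feasibility by normalising rows. Neither device exists for a general space. We use instead Gaussian concentration, and a lower bound on $\la_{\max}(\wtX+D)$ which is uniform in $D$. Section \ref{secstick} gains the missing factor $K$. Its main idea is to magnify the fluctuations of the spectrum until they become visible at the precision of Section \ref{secfirst}, and to return by convexity. Theorem \ref{main} is proved in Section \ref{secappl}, and the concentration estimates are collected in the Appendix.\\

\noindent{\bf Notations.}\\
$\bullet$ $\ip AB=\Tr(A^TB)$, $|A|$ is the Hilbert--Schmidt norm and $\|A\|$ the operator norm. For vectors, $|x|$ and $|x|_\infty$ are the Euclidean and sup norms. For random variables, $\|Y\|_q$ is the $L^q$ norm.\\
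$\bullet$ $\Pi$ is the orthogonal projection of the space of all $n\times n$ matrices onto $L$.\\
$\bullet$ $F(\xi):=\val(O\diag(\xi)O^T)$. This is a random convex function of $\xi\in\R^n$.\\
$\bullet$ $Y\prec a$, or $Y=\Op(a)$, means that for each $\alpha>0$, $|Y|\le n^\alpha a$ with overwhelming probability. All our variables have polynomially bounded moments, so this is the same as $\|Y\|_q\le n^{o(1)}a$ for each fixed $q$. The estimates are uniform in the deterministic parameters.\\
$\bullet$ $\eta:=n^{-\delta/100}$, $m:=\lceil\eta^{-3}K\rceil$ and $s:=\sqrt{m/n}$.\\
$\bullet$ We have $k\le n\eps K$, with equality if $k\ge n^{1/3}$. Together with $\si^2\ge k/n$ and Assumption \ref{ass}, this gives
\begin{equation}\label{scales}
n^{-2/3}\le\eps\le\eta^{100},\quad \si^2\le\eta^{100}K,\quad s\le\eta^{23}\sqrt\eps,\quad b-\ga_m\asymp\eta^{-2}\eps.
\end{equation}
We also use $b-\ga_j\asymp(j/n)^{2/3}$ and $\frac1n\sum_j(b-\ga_j)^{-1}\le g$.

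\section{Convergence to the Moreau envelope}\label{secfirst}

\subsection{Statement of the bounds}
Hypothesis \ref{hyp} and Assumption \ref{ass} are in force in this section and the next. The weights and the level of $\la$ satisfy
\begin{equation}\label{weights}
|y-b|\prec\eps,\qquad |p|^2\le|p|_\infty\prec K^{-1},\qquad \#\{j:p_j>0\}\prec K.
\end{equation}
Indeed, $|\la_j-\ga_j|\prec\eps$ for all $j$, and $\sum_j(\la_j-y)_+=\tau\le\eps K/g$ gives $\la_{\lceil K\rceil}-\eps/g\le y\le\la_1$. This proves the first and last bounds. The middle one is trivial if $K=1$, and otherwise $\tau=\eps K/g$. In particular $|M(\la)-b|\prec\eps$.

We state the upper bound for a wider class of spectra, because Section \ref{secstick} applies it to large perturbations of $\ga$. Say that $\xi\in\R^n$, not necessarily ordered, is \emph{admissible} if
$$b-\xi_j\ge(1-\eta)(b-\ga_{j-1})\qquad\text{for all }j>m.$$

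\begin{propo}\label{upper}
Let $\xi$ be admissible. Let $p\in\R^m$ and $y\in\R$ be any deterministic vector and number such that
$$\xi_j-\tau p_j\le y\quad(j\le m),\qquad |y-b|\prec\eps,\qquad |p|+\si|p|_\infty\prec K^{-1/2}.$$
Then
$$F(\xi)\le y+\frac\tau2|p|^2+\Op\big(\eta\eps+\tau\si^2|p|_\infty^2+s\tau|p|_\infty\big).$$
\end{propo}

\begin{propo}\label{lower}
We have $F(\la)\ge M(\la)-\Op(\eta\eps)$.
\end{propo}

\begin{proof}[Proof of Theorem \ref{first}]
By \eqref{scales}, any $\xi$ with $|\xi-\ga|_\infty\prec\eps$ is admissible. Apply Proposition \ref{upper} to $\la$, with its own weights and level. By \eqref{weights} and Proposition \ref{lower},
\begin{equation}\label{firsteq}
F(\la)=M(\la)+\Op(\eta\eps).
\end{equation}
Suppose now that $k\ge n^{1/3}$, and let $h_j=\pm\eta^{1/2}\eps\,1_{j\le J}$. The vector $p'_j=(\la_j+h_j-y)_+/\tau$ has $\Op(K)$ nonzero entries, each $\Op(1/K)$. Proposition \ref{upper} gives
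$$F(\la+h)\le\Phi_y(\la+h)+\Op(\eta\eps)\le M(\la)+\ip ph+\Op(\eta\eps).$$
On the other hand, $F(\la+h)\ge F(\la)+\sum_jh_jv_j^T\rho v_j$ for every maximiser $\rho$. Using both signs and all $J$, we get the second claim with an error $\Op(\eta^{1/2})$.
\end{proof}

\subsection{Proof of Proposition \ref{upper}}
Let $G$ be an $n\times m$ matrix with independent $\mathcal N(0,1/n)$ entries, and $S:=(G^TG)^{-1/2}$, so that $\|S-I\|\prec s$. We realise $O$ as $[V,V_\perp U]$. Here $V=GS$, the columns of $V_\perp$ are an orthonormal basis of the complement, chosen as a function of $G$, and $U$ is an independent Haar matrix of size $n-m$. With $P:=\diag(p)$, we shall bound the largest eigenvalue after the deformation
$$D:=-\frac n{2g}\,\Pi(GPG^T)\in L.$$

\noindent{\it Step 1: a fixed direction.} Fix a unit vector $x\in\R^m$ and let $w:=Gx$. For a matrix $B$ with $m$ rows, put $\nu(B):=\sup\{|AGB|:A\in L,\ |A|\le1\}$. Lemma \ref{lemL} gives
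\begin{equation}\label{typ0}
\|D\|\prec\eta^{50},\qquad |D|\prec\sqrt{n\eps},\qquad \nu(P)\prec(nK)^{-1/2},
\end{equation}
\begin{equation}\label{typ1}
\nu(x)\prec(K/n)^{1/2},\qquad |\Pi(ww^T)|\prec\sqrt k/n.
\end{equation}
As the $A_i$ are traceless, Wick's formula yields $\E\,w^TDw=-\tau x^TPx$ and
$$\E|Dw|^2=\frac1{4g^2n}\Big(2k|p|^2+2|Px|^2\sum_{i,j}|A_iA_j+A_jA_i|^2\Big).$$
Since $\sum_{i,j}|A_iA_j|^2=\Tr(\sum_iA_i^2)^2\le\si^2k$, we obtain
$$\E|Dw|^2\le a^2:=\frac\tau{2g}\big(|p|^2+4\si^2|p|_\infty^2\big)\prec\eps.$$
The differential of $G\mapsto D$, for the Hilbert--Schmidt norms, is bounded by $n\nu(P)/g$. Hence the gradients of $|Dw|$ and $w^TDw$ are bounded respectively by
$$\|D\|+\frac ng\nu(P)\nu(x)\prec1,\qquad 2|Dw|+\frac ng\nu(P)|\Pi(ww^T)|\prec\sqrt\eps.$$
By \eqref{conc},
\begin{equation}\label{typ2}
|Dw|\le a+\Op(n^{-1/2}),\qquad |w^TDw+\tau x^TPx|\prec\sqrt{\eps/n}.
\end{equation}

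\noindent{\it Step 2: all directions.} Fix a small $\alpha>0$. Let $\Omega_x$ be the set of matrices $G$ for which \eqref{typ0}--\eqref{typ2} hold with the factor $n^\alpha$. It has probability at least $1/2$. Let $x$ range over a $1/n$-net of the sphere with at most $(3n)^m$ points. By \eqref{blow}, with overwhelming probability there is, for every such $x$, a matrix $G'\in\Omega_x$ with $|G-G'|\prec s$. Primes will denote quantities built from $G'$. Since $\alpha$ is arbitrary, we absorb its effect in $\prec$.

Put $e:=w-w'$ and $\Delta:=D-D'=-\frac n{2g}\Pi\big((G-G')P(G+G')^T\big)$. Then $|e|\prec s$ and
$$|\Delta|\le\frac n{2g}\big(\nu(P)+\nu'(P)\big)|G-G'|\prec s\sqrt{n/K}.$$
As $\Delta\in L$, it follows that
$$|Dw|\le|D'w'|+|\Delta|\nu'(x)+\|D\||e|\le a+\Op(s),$$
$$w^TDw-w'^TD'w'=\ip\Delta{\Pi(w'w'^T)}+\ip e{D(2w-e)}=\Op(s\sqrt\eps).$$
Therefore $\|DG\|\le a+\Op(s)$ and $\|G^TDG+\tau P\|\prec s\sqrt\eps$. Multiplying by $S$, we get
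\begin{equation}\label{top}
\|V^TDV+\tau P\|\prec\eta\eps+s\tau|p|_\infty,\qquad \|DV\|^2\le a^2+\Op(\eta\eps).
\end{equation}

\noindent{\it Step 3: the Schur complement.} Condition on $G$, and set
$$B:=V_\perp^TDV,\qquad D_\perp:=V_\perp^TDV_\perp,\qquad R:=\diag\big((y-\xi_j)^{-1}\big)_{j>m}.$$
Admissibility and \eqref{scales} give $y-\xi_j\ge(1-2\eta)(b-\ga_{j-1})$ for $j>m$. Hence $R$ is positive definite, $\Tr R\le(1+3\eta)ng$ and $\|R\|=O(\eta^2/\eps)$. Moreover $|\Tr D_\perp|=|\Tr V^TDV|\le m\|D\|$. We apply \eqref{chevet} twice, using $|R|^2\le\|R\|\Tr R$ and $|B|\le\sqrt m\|B\|$:
$$\|R^{1/2}U^TD_\perp UR^{1/2}\|\prec\|D\|+\sqrt{\eps\|R\|}+s^2\|R\|\prec\eta,$$
$$\|B^TURU^TB\|\le\Big(\frac{\Tr R}{n-m}+\Op\big(s^2\|R\|+s\|R\|^{1/2}\big)\Big)\|B\|^2\le ga^2+\Op(\eta\eps).$$
Let $z\ge y$. By the first estimate, the lower right block of $z-\diag(\xi)-O^TDO$ is at least $(1-\Op(\eta))R^{-1}$. By the second one and \eqref{top}, its Schur complement is at least
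$$z-\max_{j\le m}(\xi_j-\tau p_j)-ga^2-\Op(\eta\eps+s\tau|p|_\infty).$$
As soon as this is nonnegative, $F(\xi)\le z$. Since $ga^2=\frac\tau2|p|^2+2\tau\si^2|p|_\infty^2$, the proposition follows.\qed

\subsection{Proof of Proposition \ref{lower}}
Let $p$ be the weights of $\la$, and set
$$\rho_0:=\sum_jp_jv_jv_j^T,\qquad T:=\la_1-\wtX\succeq0.$$
By \eqref{weights}, $\ip{\rho_0}T\prec\eps$ and $|T\rho_0^{1/2}|\prec\eps$.

Fix a constant $C_0\ge1$ which bounds $\|X_n\|$. A minimiser in \eqref{val} satisfies $D\preceq T\preceq2C_0$. The set $\{D\in L:D\preceq2C_0\}$ has diameter $O(n)$, because its elements are traceless. It thus contains a deterministic $n^{-2}$-net $\mathcal N$ with $e^{O(k\log n)}$ points. It suffices to bound $\la_{\max}(\wtX+D)$ from below for those $D\in\mathcal N$ which satisfy
\begin{equation}\label{cand}
\la_{\max}(\wtX+D)\le\la_1+n^{-2}.
\end{equation}
Such a matrix may have very negative eigenvalues, so its Hilbert--Schmidt norm is not the right measure of its size. If $\theta_1,\dots,\theta_n$ are its eigenvalues, we use
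$$H(D):=\sum_i\min(\theta_i^2,|\theta_i|).$$

\begin{lem}\label{coerc}
Simultaneously for all $D\in\mathcal N$ satisfying \eqref{cand}, $H(D)\prec n\eps$.
\end{lem}

We may thus restrict $D$ to the deterministic set $\mathcal N':=\{D\in\mathcal N:H(D)\le n^{1+\alpha}\eps\}$, where again $\alpha$ is arbitrarily small and is absorbed in $\prec$. Let $\zeta:=\eta^{10}$ and $t:=\eta^2$. For $D\in\mathcal N'$, let $Q$ be its spectral projection on $\R\setminus[-\zeta,\zeta]$, and put
$$\phi:=D(I-Q),\qquad R:=(T+t)^{-1},\qquad B:=\phi\rho_0^{1/2}.$$
Writing $|\cdot|_1$ for the trace norm, and using $\Tr D=0$, we have
\begin{equation}\label{split}
|\phi|^2\prec n\eps,\qquad |\Tr\phi|\le|DQ|_1\prec n\eps/\zeta,\qquad \operatorname{rank}Q\prec n\eps/\zeta^2.
\end{equation}

\begin{lem}\label{unif}
Simultaneously for all $D\in\mathcal N'$,
$$\ip B{RB}=g|\phi|^2/n+\Op(\eta\eps),\qquad |QRB|\prec\eta^8\sqrt\eps.$$
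\end{lem}

\begin{lem}\label{proj}
We have $\|\Pi\rho_0\|\prec\eta^{50}/n$ and $\frac n{4g}|\Pi\rho_0|^2\le\frac\tau2|p|^2+\Op(\eta\eps)$.
\end{lem}

We first deduce the proposition from these lemmas. We test $D-T$ on the matrix
$$Y:=\rho_0^{1/2}+(I-Q)RB.$$
We have $|RB|^2\le\ip B{RB}/t\prec\eps/t$, hence $|Y|^2=1+\Op(\eta)$. Since $D(I-Q)=\phi$ and $\|\phi\|\le\zeta$,
$$\ip Y{DY}=\ip{\rho_0}D+2\ip B{RB}+\Op(\zeta\eps/t).$$
Next, $|T^{1/2}(I-Q)RB|\le|R^{1/2}B|+O(|QRB|)$, and the cross term in $\ip Y{TY}$ is at most $2|T\rho_0^{1/2}||RB|\prec\eta\eps$. So
$$\ip Y{TY}\le\ip{\rho_0}T+\ip B{RB}+\Op(\eta\eps).$$
Finally, as $D\in L$, Lemma \ref{proj} and \eqref{split} give
$$\ip{\rho_0}D=\ip{\Pi\rho_0}{\phi+DQ}\ge-|\Pi\rho_0||\phi|-\Op(\eta^{40}\eps).$$
Combining the three estimates with Lemma \ref{unif}, and then minimising over $|\phi|$, we find
\begin{align*}
\ip Y{(D-T)Y}&\ge-\ip{\rho_0}T-|\Pi\rho_0||\phi|+\frac gn|\phi|^2-\Op(\eta\eps)\\
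&\ge-\ip{\rho_0}T-\frac\tau2|p|^2-\Op(\eta\eps)=M(\la)-\la_1-\Op(\eta\eps).
\end{align*}
The left hand side is at most $(\la_{\max}(\wtX+D)-\la_1)|Y|^2$, and $|M(\la)-\la_1|\prec\eps$. This proves the proposition.\qed

\begin{proof}[Proof of Lemma \ref{coerc}]
Let $\beta:=1/(4C_0)$, $f:=(I-\beta D)^{-1}$ and $\psi:=Df$. Then $f=I+\beta\psi$ and $0\preceq f\preceq2$. We have $fDf=\psi+\beta\psi^2$ and $fTf\preceq2T+2\beta^2\psi T\psi\preceq2T+\beta\psi^2$, so that
\begin{equation}\label{mobius}
f(D-T)f\succeq\psi-2T.
\end{equation}
Under \eqref{cand}, this gives $\ip{\rho_0}\psi\le2\ip{\rho_0}T+4n^{-2}\prec\eps$. On the other hand, $\|\psi\|\le1/\beta$, $|\psi|^2=O(H(D))$ and
$$\Tr\psi=\Tr(\psi-D)=\beta\Tr(D^2f)\asymp H(D).$$
Apply \eqref{bernstein} with $q=k\log^2n$, and take a union bound over $\mathcal N$. Since $k|p|^2\le k|p|_\infty\prec n\eps$, we get, for all $D\in\mathcal N$,
\begin{equation}\label{huber}
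\ip{\rho_0}\psi\ge\frac{cH(D)}n-\frac1n\Op\Big(|p|\sqrt{kH(D)}+k|p|_\infty\Big)\ge\frac{cH(D)}{2n}-\Op(\eps).
\end{equation}
The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{unif}]
For fixed $D$, the functions $|R^{1/2}B|$ and $|QRB|$ of $O$ are Lipschitz with constant $3\zeta|p|_\infty^{1/2}/t\prec\eta^8K^{-1/2}$. By \eqref{conc} with $q=k\log^2n$, they differ from their $L^2$ norms by $\Op(\eta^8\sqrt\eps)$, simultaneously on $\mathcal N'$. It remains to compute these $L^2$ norms.

Fix $j$, write $v=v_j$, and let $r\le1/t$ be the corresponding eigenvalue of $R$. Decompose $\phi v=\omega v+x$, with $x\perp v$. By \eqref{split},
$$\E|\phi v|^2=\frac{|\phi|^2}n\prec\eps,\qquad \E\,\omega^2=\frac{(\Tr\phi)^2+2|\phi|^2}{n(n+2)}\prec\frac{\eps^2}{\zeta^2}\le\eta^{80}\eps.$$
Hypothesis \ref{hyp} gives
$$\frac{\Tr R}n=\int\frac{d\mu(z)}{b+t-z}+\Op(n^{-2/3}t^{-2})=g+O(\sqrt t).$$
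Hence $\E[R\,|\,v]=\bar gI+(r-\bar g)vv^T$, with $\bar g=(\Tr R-r)/(n-1)=g+O(\eta)$, and
$$\E\ip{\phi v}{R\phi v}=\bar g|\phi|^2/n+(r-\bar g)\E\,\omega^2=g|\phi|^2/n+\Op(\eta\eps).$$
Now write $Rx=r'x+z$, with $z$ orthogonal to $v$ and $x$. Then $0\le r'\le1/t$ and $|z|\le|x|/t$. Given $v$, the law of $z$ is invariant under the rotations of $\{v,x\}^\perp$. Since $Q\phi=0$, we have $Qx=-\omega Qv$, and so $QR\phi v=(r-r')\omega Qv+Qz$. Therefore
$$\E|QR\phi v|^2\le\frac2{t^2}\Big(\E\,\omega^2+\frac{\operatorname{rank}Q}{n-2}\E|\phi v|^2\Big)\prec\eta^{76}\eps.$$
Averaging these two estimates with the weights $p_j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{proj}]
The first bound follows from Lemma \ref{lemL}. The orthogonal group acts irreducibly on the traceless symmetric matrices, whose dimension is at least $n^2/2$. Hence $\E|\Pi\rho_0|^2\le2k|p|^2/n^2$. The vector $p$ is supported on the first $m$ coordinates. Write the first $m$ columns of $O$ as $V=GS$, as before. The gradient of $O\mapsto|\Pi\rho_0|$ is at most
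$$2\sup_{A\in L,\,|A|\le1}|AV\diag(p)|\le2|p|_\infty\|S\|\,\nu(I_m)\prec s/K.$$
By \eqref{conc}, $|\Pi\rho_0|\le\big(\sqrt{2k}\,|p|+\Op(\eta^{-3/2})\big)/n$. We conclude by squaring, since $k|p|^2\prec n\eps$ and $n\eps\ge n^{1/3}\ge\eta^{-50}$.
\end{proof}

\section{Sticking on the scale of the fluctuations}\label{secstick}

\subsection{Statement of the result}
The next theorem is the counterpart, for optimal deformations, of the sticking theorem of \cite{BGM}. Up to a deterministic shift, the error is smaller than the spacing of the eigenvalues involved.

\begin{Th}\label{stick}
Suppose that Hypothesis \ref{hyp} and Assumption \ref{ass} hold, and that $\si$ is bounded. There are $c>0$ and deterministic numbers $d_n$, which depend on $\mu$ and $L$ but not on $\la$, such that $|d_n|\le n^{-c}\eps$ and, with overwhelming probability,
$$|\val(\wtX)-M(\la)-d_n|\le n^{-c}\,\frac\eps K.$$
\end{Th}

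\subsection{Proofs}
If $K\le\eta^{-1/2}$, the theorem follows from \eqref{firsteq}, with $d_n=0$. We assume from now on that $K>\eta^{-1/2}$. As $k\le\si^2n$, we then have
\begin{equation}\label{scales2}
\tau=\eps K/g=O(1),\qquad K=O(n^{2/5}),\qquad s\sqrt K\le\eta.
\end{equation}
In this section $p$ and $y$ are the weights and the level of the vector $\ga$ of quantiles, and $\Gamma:=\diag(\ga)$. The proof of \eqref{weights} gives $b-y=O(\eps)$ and $|p|_\infty=O(1/K)$. We treat the eigenvalues and the eigenvectors separately.

\begin{lem}\label{dilate}
The three quantities $F(\la)-F(\ga)$, $M(\la)-M(\ga)$ and $\Phi_y(\la)-M(\ga)$ are all equal to $\ip p{\la-\ga}+\Op(\eta^{1/2}\eps/K)$.
\end{lem}

\begin{lem}\label{flat}
Simultaneously for all maximisers $\rho$ of the program with objective $O\Gamma O^T$, we have $\|\rho\|\prec\eta^{1/4}K^{-1/2}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{stick}]
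By Lemma \ref{dilate}, it is enough to show that $F(\ga)$ is concentrated. Let $u:=\eta^{1/5}K^{-1/2}\ge1/n$, and
$$\chi(O):=\min\big\{|(b-\Gamma)^{1/2}O^T\rho^{1/2}|:\ \rho\in\mathcal S,\ \|\rho\|\le u\big\}.$$
By Lemma \ref{flat}, $F(\ga)=b-\chi^2$ with overwhelming probability. Thus $\chi\prec\sqrt\eps$, by \eqref{firsteq} applied to $\ga$. The function $\chi$ is $O(\sqrt u)$-Lipschitz, so \eqref{conc} gives
$$F(\ga)=b-(\E\chi)^2+\Op\big(\sqrt{\eps u/n}\big).$$
By \eqref{scales2},
$$\frac{\eps u/n}{(\eps/K)^2}=\eta^{1/5}K^{5/6}n^{-1/3}=O(\eta^{1/5}).$$
The theorem therefore holds with $d_n:=b-(\E\chi)^2-M(\ga)$. The bound on $d_n$ comes from \eqref{firsteq}.
\end{proof}

Both lemmas rest on the following consequence of Proposition \ref{upper}.

\begin{lem}\label{pert}
Let $\ga+h$ be admissible, and let $m_0\le m$. Suppose that $p_j=0$ and $\ga_j+h_j\le y$ for $m_0<j\le m$, and that $\sum_{j\le m_0}h_j^2\prec\eta\eps^2K$. Then $F(\ga+h)$ and $\Phi_y(\ga+h)$ are both at most $M(\ga)+\ip ph+\Op(\eta\eps)$.
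\end{lem}

\begin{proof}
Let $p'_j:=p_j+h_j1_{j\le m_0}/\tau$. Then $|p'-p|\prec(\eta/K)^{1/2}$, and $\ga_j+h_j-\tau p'_j\le y$ for all $j$. Hence
$$\Phi_y(\ga+h)\le y+\frac\tau2|p'|^2=M(\ga)+\ip ph+\Op(\eta\eps).$$
Proposition \ref{upper} applies to $p'$. Its error terms are $\tau\si^2|p'|_\infty^2\prec\si^2\eps(K^{-1}+\eta)\prec\eta\eps$ and $s\tau|p'|_\infty\prec s\sqrt K\eps\le\eta\eps$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dilate}]
Let $h:=\la-\ga$ and $N:=\eta^{1/2}K\ge1$. Choose $m_0\asymp K$ such that $\ga_{m_0}\le y-\eps$. Hypothesis \ref{hyp} gives
$$\sum_{j\le m_0}(Nh_j)^2\prec N^2n^{-4/3}K^{1/3}=\eta\eps^2K.$$
It also gives $N|h_j|\le\eps$ for $m_0<j\le n/2$, and $N|h_j|\prec Kn^{-2/3}\le\eta^2$ for $j>n/2$. So Lemma \ref{pert} applies to $Nh$ and to $-Nh$. Together with Proposition \ref{lower} for $\ga$, it yields
$$F(\ga\pm Nh)-F(\ga)\le\pm N\ip ph+\Op(\eta\eps).$$
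By convexity,
$$\frac{F(\ga)-F(\ga-Nh)}N\le F(\ga+h)-F(\ga)\le\frac{F(\ga+Nh)-F(\ga)}N.$$
Since $\eta\eps/N=\eta^{1/2}\eps/K$, this proves the claim for $F$. The same argument applies to the convex functions $M\le\Phi_y$, which agree at $\ga$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flat}]
A large eigenvalue of $\rho$ would make the value too sensitive to a rank one spike in the corresponding direction. Take $O$ in $SO(n)$, and let $t:=\eta^{1/2}\eps\sqrt K$. For a deterministic unit vector $w$, the eigenvalues $\ga+h$ of $\Gamma+tww^T$ satisfy $h_j\ge0$ and $\sum h_j=t$, and $\ga_j+h_j\le\ga_{j-1}$ for $j\ge2$. Lemma \ref{pert} with $m_0=m$ gives
\begin{equation}\label{spike}
\val\big(O(\Gamma+tww^T)O^T\big)\le M(\ga)+\Op(\eta\eps+t/K).
\end{equation}
Let $\Omega_w$ be the set of $O$ for which this holds with a given small factor $n^\alpha$. For each $J\le n$, take a $1/10$-net $\mathcal N_J$ of the unit sphere of the first $J$ coordinates, with at most $21^J$ points. By \eqref{blow}, $\operatorname{dist}(O,\Omega_w)\prec\sqrt{J/n}$, simultaneously for all $J$ and all $w\in\mathcal N_J$.

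Let $\rho$ be a maximiser and $u:=\|\rho\|$. We may suppose that $u\ge\eta^{1/4}K^{-1/2}$, in which case $\eps/u\le\eta^{49}$ by \eqref{scales} and \eqref{scales2}. Put $T:=b-\Gamma$ and $Z:=O^T\rho^{1/2}$, so that
$$|T^{1/2}Z|^2=b-F(\ga)\prec\eps.$$
A top unit eigenvector $w_0$ of $ZZ^T$ satisfies $w_0^TTw_0\prec\eps/u$. It therefore has at most $1/100$ of its squared norm beyond some index $J\prec n(\eps/u)^{3/2}$. Choose $w\in\mathcal N_J$ with $\ip w{w_0}\ge3/4$, and then $O'\in\Omega_w$ with $d:=|O-O'|\prec(\eps/u)^{3/4}$. The matrix $Z':=O'^T\rho^{1/2}$ satisfies $|Z-Z'|\le d\sqrt u$. Hence $|w^TZ'|\ge(\frac34-d)\sqrt u\ge\frac12\sqrt u$, and
$$|T^{1/2}Z'|^2-|T^{1/2}Z|^2\prec d\sqrt{\eps u}+d^2u\prec\eps(\eps/u)^{1/4}\le\eta\eps.$$
The feasible set does not depend on $O$. Testing \eqref{spike} at $O'$ on $\rho$, we get
$$F(\ga)+tu/4\le M(\ga)+\Op(\eta\eps+t/K).$$
By Proposition \ref{lower}, $u\prec\eta\eps/t+1/K\le2\eta^{1/4}K^{-1/2}$.
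\end{proof}

\section{Application to classical matrices and constraints}\label{secappl}

The previous results hold for every sequence of spectra satisfying Hypothesis \ref{hyp}, hence uniformly over the spectra which satisfy it with a given $o(1)$. By conditioning on the eigenvalues, they apply, with probability tending to one, to any orthogonally invariant matrix for which the hypothesis holds with probability tending to one.

\subsection{The GOE: proof of Theorem \ref{main}}
Here $\mu$ is the semicircle law, $b=2$, $g=1$ and $\tau=k/n$. Hypothesis \ref{hyp} is the rigidity theorem of \cite{EYY}.

$\bullet$ {\it Part (1).} The number $K$ is bounded, so Theorem \ref{first} gives $\val(W)=M(\la)+o(n^{-2/3})$ in probability. The variable $n^{2/3}(M(\la)-2)$ is the maximum which defines $\mathcal M_\kappa$, with $n^{2/3}(\la_j-2)$ in place of $\mathfrak a_j$ and $kn^{-1/3}$ in place of $\kappa$. Only the indices with $\la_j>\la_1-\tau$ carry weight. Their number is tight, because $\mathfrak a_j\to-\infty$. The maximum over a fixed number of indices is a continuous function of the points and of the parameter, and the convergence follows.

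$\bullet$ {\it Part (2).} Let $y=2-\ell'$ be the level of $\ga$. The density of $\mu$ at $2-x$ is equivalent to $\sqrt x/\pi$, and $K\to\infty$. Thus
$$\tau=\sum_j(\ga_j-y)_+\sim\frac{4n}{15\pi}\ell'^{5/2},\qquad \sum_j(\ga_j-y)_+^2\sim\frac{16n}{105\pi}\ell'^{7/2}.$$
It follows that $\ell'\sim\ell\asymp\eps$ and $M(\ga)=2-\ell'+(\frac27+o(1))\ell'$. Since $|M(\la)-M(\ga)|\le|\la-\ga|_\infty=o(\ell)$, Theorem \ref{first} gives the claim.

$\bullet$ {\it Part (3).} Decreasing $\delta$, we may assume that $K>\eta^{-1/2}$. Note that $\eps/K\asymp(n\sqrt\ell)^{-1}$. By Theorem \ref{stick} and Lemma \ref{dilate}, in probability,
\begin{equation}\label{linear}
\val(W)=d_n+y+\frac{\ell'^2}{2\tau}\sum_jf\Big(\frac{\la_j-2}{\ell'}\Big)+o\Big(\frac1{n\sqrt\ell}\Big),\qquad f(x):=(1+x)_+^2.
\end{equation}
For a function $f_1$, let
$$\mathcal L(f_1):=\sum_jf_1\Big(\frac{\la_j-2}{\ell'}\Big)-n\int f_1\Big(\frac{x-2}{\ell'}\Big)d\mu(x).$$
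We use two known results. By \cite[Theorem 2.11]{LSX}, if $f_1\in C_c^2(\R)$ and $n^{-2/3+c}\le\ell'\le n^{-c}$, then $\mathcal L(f_1)$ converges to a Gaussian variable with mean $f_1(0)/4$ and variance $\frac1{2\pi}\int|\omega||\hat h(\omega)|^2d\omega$. Here $\hat h$ is the unitary Fourier transform of $h(x)=f_1(-x^2)$. By \cite[Theorem 1.1 and Remark 1.3]{BMP}, for $\Re z\in[-2,2]$ and all small $\Im z>0$,
$$\E\Big|\Tr(W-z)^{-1}-n\int\frac{d\mu(x)}{x-z}\Big|\le\frac C{\Im z}.$$

With probability tending to one no eigenvalue exceeds $2+\ell'$, so we may cut $f$ off smoothly beyond $1$. For small $r>0$, write $f=f_1+f_2$, where $f_1\in C_c^2$, and $f_2$ is $C^{1,1}$, supported in $[-1-r,-1+r]$, with $|f_2''|\le C$. The Helffer--Sj\"ostrand formula, with a cut-off at height $\ell'$, gives
$$\E|\mathcal L(f_2)|\le C\int\big(|f_2|+|f_2'|+|f_2''|\big)=O(r).$$
Letting $r\to0$, we see that the central limit theorem holds for $f$. For $h(x)=(1-x^2)_+^2$ we have $\hat h(\omega)=8|\omega|^{-5/2}J_{5/2}(|\omega|)$. By the Weber--Schafheitlin integral, the variance is
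$$\frac{64}\pi\int_0^\infty\omega^{-4}J_{5/2}(\omega)^2d\omega=\frac{64}\pi\cdot\frac1{36\pi}=\Big(\frac4{3\pi}\Big)^2.$$
Finally $\frac{\ell'^2}{2\tau}\cdot\frac4{3\pi}\sim\frac5{2n\sqrt\ell}$, and \eqref{linear} completes the proof.\qed

\begin{rmq}\label{spiked}{\rm
The proof of part (1) uses only Hypothesis \ref{hyp} and the convergence of the top eigenvalues. Consider $W+\sum_{i\le r}\theta_iu_iu_i^T$, where $r$ is fixed, the $u_i$ are orthonormalised Gaussian vectors as in \cite{BGM}, and each $n^{1/3}(\theta_i-1)$ converges. The top eigenvalues converge by \cite{BV}, and the hypothesis follows from this and from interlacing. So part (1) holds, with the deformed Airy process of \cite{BV} in place of $(\mathfrak a_j)$. By \cite{EYY}, part (1) also holds for real Wigner matrices with subexponential entries and the variances of the GOE, provided $L$ is conjugated by an independent Haar matrix.}
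\end{rmq}

\subsection{Classical constraints}\label{secex}
The following spaces have $\si^2\asymp k/n$. Theorem \ref{first} applies to them whenever $k\le n^{2-c}$, and Theorem \ref{stick} whenever $k=O(n)$.
\begin{itemize}
\item The traceless block diagonal matrices with blocks of size $d$, which occur in synchronisation over the orthogonal group. Here $k=n(d+1)/2-1$ and $\si^2\le(d+1)/2$.
\item The matrices supported on the edges of any $d$-regular graph. Then $\mathcal S$ is the feasible set of the Lov\'asz theta program, $k=nd/2$ and $\si^2=d/2$.
\item A uniformly random space of dimension $k$, independent of the objective. Each element of a uniform orthonormal basis has norm $O(n^{-1/2})$ with overwhelming probability, so $\si^2=O(k/n)$.
\end{itemize}
The first example with $d=1$ is the Max-Cut relaxation, and part (3) of Theorem \ref{main} reads as follows. The exponent is the one predicted in \cite{AB}.

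\begin{cor}\label{maxcut}
Let $\operatorname{SDP}(W):=\max\{\Tr(WY):Y\succeq0,\ Y_{ii}=1\text{ for all }i\}$. There are deterministic numbers $E_n$ such that
$$\frac25\Big(\frac{15\pi}{4n}\Big)^{1/5}\big(\operatorname{SDP}(W)-E_n\big)$$
converges in law to a standard Gaussian variable.
\end{cor}

\subsection{Constraints which violate the assumption}\label{secfail}

\subsubsection{The assumption is essentially sharp}
Take disjoint sets of indices $I$ and $I'$, of sizes $d\le d'$, and impose $\rho_{ij}=0$ on $I\times I'$. Then $k=dd'$ and $\si^2=d'/2$. The projection on the top eigenvector of the minor of $W$ obtained by deleting $I$ is feasible. If $k\ge n^{1/3+c}$, we get, in probability,
$$2-\val(W)\le O(d/n)+o(\eps)=O(\eps K/\si^2)+o(\eps).$$
So part (2) of Theorem \ref{main} fails for this space when $\si^2\gg K$.

\subsubsection{Few constraints}
If $k\le n^{1/3-c}$, the Tracy--Widom limit holds for \emph{every} space $L$. Indeed, \eqref{mobius} and the first inequality of \eqref{huber} do not use Assumption \ref{ass}. With $\rho_0=v_1v_1^T$ they give, for all $D\in\mathcal N$,
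$$\big(\la_{\max}(\wtX+D)-\la_1\big)|fv_1|^2\ge v_1^T\psi v_1\ge-\Op(k/n).$$
Moreover $|fv_1|^2\ge1+2\beta v_1^T\psi v_1\ge1/2$. Hence $0\le\la_1-\val(\wtX)\prec k/n$.

\section{Appendix}

In this appendix $G$ and $G'$ are independent matrices with $n$ rows, at most $n$ columns, and independent $\mathcal N(0,1/n)$ entries.

\subsection{Concentration inequalities}
The law of $G$ and the Haar measure on $SO(n)$ satisfy logarithmic Sobolev inequalities with constant $O(1/n)$ \cite[Sections 2.3 and 4.4]{AGZ}. By \cite{AS}, for every locally Lipschitz $f$ and every $q\ge2$,
\begin{equation}\label{conc}
\|f-\E f\|_q\le C\sqrt{q/n}\,\big\||\nabla f|\big\|_q.
\end{equation}
Applied to the distance to a set $\Omega$ of probability at least $1/2$, this gives
\begin{equation}\label{blow}
\mathbb P\big(\operatorname{dist}(\cdot,\Omega)>C\sqrt{q/n}\big)\le e^{-q}.
\end{equation}
The joint law of the conjugates by $O$ of commuting symmetric matrices is the same on $O(n)$ and on $SO(n)$, so we pass freely from one group to the other.

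We also use three classical bounds. If $G$ has $m$ columns, then $\|G^TG-I\|\prec\sqrt{m/n}$ \cite{DS}. Chevet's inequality states that $\sqrt n\,\E\|AGB\|\le\|A\||B|+|A|\|B\|$ \cite{DS}. Finally, a centred Gaussian matrix $Z$ whose dimensions are polynomial in $n$ satisfies \cite[Theorem 4.1.1]{T}
\begin{equation}\label{nck}
\|Z\|\prec\|\E ZZ^T\|^{1/2}+\|\E Z^TZ\|^{1/2}.
\end{equation}

\subsection{Quadratic forms in a Haar matrix}
The next lemma combines Gaussian decoupling with the comparison through the polar decomposition, which goes back to \cite{MP}. Write $B^\circ:=B-\frac{\Tr B}nI$.

\begin{lem}\label{decouple}
Let $B$ be symmetric, let $\Psi$ be a seminorm, and let $q\ge2$. Then $\|\Psi(GBG^T-\E GBG^T)\|_q$ is at most $\|\Psi(GBG'^T+G'BG^T)\|_q$. If $B$ is $n\times n$ and traceless, the same bound holds for $\|\Psi(OBO^T)\|_q$, up to a universal constant. Consequently, for symmetric $n\times n$ matrices $A,B$ and any matrix $Y$ with $n$ rows,
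\begin{equation}\label{bernstein}
\|\ip A{OB^\circ O^T}\|_q\le\frac Cn\big(\sqrt q\,|A||B|+q\|A\|\|B\|\big),
\end{equation}
\begin{equation}\label{chevet}
\|Y^TOB^\circ O^TY\|\prec\frac1n\big(\|B\||Y|^2+|B||Y|\|Y\|\big).
\end{equation}
\end{lem}

\begin{proof}
The matrix $GBG^T-G'BG'^T$ has the law of $GBG'^T+G'BG^T$, so the first claim is Jensen's inequality. For the second, take $G$ square and write $G=O\Sigma$, where $\Sigma=(G^TG)^{1/2}$ is independent of $O$. By Schur's lemma, $\E\Sigma B\Sigma=\beta B$ for all traceless symmetric $B$, with $\beta=\E(\Sigma_{11}\Sigma_{22}+\Sigma_{12}^2)$. This number is bounded below, because $\Sigma_{ii}\ge(G^TG)_{ii}/\|G\|$. Since $\E[GBG^T\,|\,O]=\beta OBO^T$, Jensen's inequality applies again.

Now \eqref{bernstein} is the usual moment bound for the Gaussian bilinear form with matrix $A\otimes B^\circ$. For \eqref{chevet}, apply Chevet's inequality to $Y^TGB^\circ G'^TY$, first in $G'$ and then in $G$. Higher moments follow, since all moments of a Gaussian norm are comparable.
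\end{proof}

\subsection{Projections on the space of constraints}
Recall that $\nu(B)=\sup\{|AGB|:A\in L,\ |A|\le1\}$.

\begin{lem}\label{lemL}
For a deterministic matrix $B$ with at most $n$ columns, we have $\nu(B)\prec(|B|+\si\|B\|)/\sqrt n$. If $B$ is symmetric and $Z$ is either $GBG^T$ or $OBO^T$, then
$$|\Pi Z|\prec\frac{\sqrt k\,|B|}n,\qquad \|\Pi Z\|\prec\frac{\si(|B|+\si\|B\|)}n.$$
\end{lem}

\begin{proof}
The number $\nu(B)$ is the norm of the Gaussian operator $\mathcal T:A\mapsto AGB$ defined on $L$. One computes
$$\E\,\mathcal T^*\mathcal T=\frac{|B|^2}n\operatorname{Id},\qquad \E\,\mathcal T\mathcal T^*Y=\frac1n\Big(\sum_iA_i^2\Big)YB^TB,$$
and \eqref{nck} gives the first bound.

Since $\Pi I=0$, Lemma \ref{decouple} reduces the other two bounds to the case $Z=G'BG^T$. Each coordinate $\ip{A_i}Z$ is then $\Op(|B|/n)$, which bounds $|\Pi Z|$. Given $G$, the matrix $\Pi Z=\sum_i\ip{A_iGB}{G'}A_i$ is a centred Gaussian vector of $L$, with covariance at most $\nu(B)^2/n$ times the identity. Choosing the basis $(A_i)$ so that this covariance is diagonal, we find $\|\E[(\Pi Z)^2\,|\,G]\|\le\si^2\nu(B)^2/n$. We conclude by \eqref{nck}.
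\end{proof}

\end{document}
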